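\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\def\rit{{\mathbb R}}
\def\eps{\varepsilon}
\def\Orr{\mathrm{Orr}}
\def\Airy{\mathrm{Airy}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\Remark{{\noindent \it Remark. }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\centerline{\Large \bf The unstable spectrum of linearized Navier Stokes}
\bigskip
\centerline{\Large \bf equations near a concave shear layer}
\bigskip
\centerline{Claude. Autonomous unpublished manuscript}

\subsubsection*{Abstract}

We determine the unstable spectrum of the Navier Stokes equations linearized near a smooth concave shear layer $U$ in the half plane, at small viscosity $\nu$. Among all wave numbers $\alpha\ge K\nu$, the unstable ones form exactly one interval $(\alpha_-,\alpha_+)$. Each of them carries a single unstable eigenvalue, which is simple and crosses the imaginary axis transversally at both ends. If $U''$ vanishes to order $n\ge0$ at the wall, then $\alpha_-\sim C_-\nu^{1/4}$ and $\alpha_+\sim C_+\nu^{1/(2n+6)}$. This proves the classical exponent $1/10$ for the upper branch of the Blasius profile. For the Blasius, exponential, error function and hyperbolic tangent profiles, the description of the spectrum holds for every $\alpha\ne0$. We also find the optimal exponential decay rate of the remaining part of the solution.

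\section{Introduction}

We consider the incompressible Navier Stokes equations in $\rit\times\rit_+$, linearized near a shear flow $(U(y),0)$:
\beq\label{NS}
\partial_t v+U\partial_x v+(U'v_2,0)-\nu\Delta v+\nabla p=0,\qquad \nabla\cdot v=0,\qquad v|_{y=0}=0 .
\eeq
A Fourier transform in $x$ turns (\ref{NS}) into $\partial_tv_\alpha=L_\alpha v_\alpha$, where $L_\alpha$ acts on divergence free fields of $L^2(\rit_+)$. By complex conjugation it is enough to consider $\alpha>0$.

A concave profile is stable for Euler equations. The asymptotic theory of Tollmien, Schlichting and Lin predicts that viscosity makes it unstable precisely between two marginal curves $\alpha_\pm(\nu)$, see \cite{DR}. Unstable modes were constructed rigorously by Grenier, Guo and Nguyen \cite{GGN}. The results closest to ours are the following.

\begin{itemize}
\item Bian and Grenier \cite{BG} treat analytic concave profiles and small $\alpha$. Their main theorem gives a unique unstable mode for $\nu^{1/4}\lesssim\alpha\lesssim\nu^{1/6}$ and splits the solution into this mode and a remainder. The properties of the Tietjens function and the simplicity of the eigenvalue rest partly on numerical observation. The dispersion relation is studied further in \cite{BDG}.

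\item Chen, Wu and Zhang \cite{CWZ} remove analyticity. Assuming $U''(0)<0$, they prove that neutral modes exist at the scales $\nu^{1/4}$ and $\nu^{1/6}$. Their theorem asserts neither uniqueness nor stability outside the band, and they leave open the upper branch of the Blasius profile.

\item In a channel, Almog and Helffer \cite{AH} prove stability of symmetric flows away from the Tollmien Schlichting range. For Poiseuille flow, Li, Wang and Zhang \cite{LWZ} prove uniqueness, simplicity and transversality within that range.
\end{itemize}

We prove the whole prediction in the half plane, with no restriction on the wave speed, and we allow $U''$ to vanish at the wall. We assume that $U\in C^\infty([0,+\infty))$ satisfies, after a choice of units,

\begin{itemize}
\item[(H1)] $U(0)=0$, $U'(0)=1$, $U(+\infty)=1$, and $U''<0$ on $(0,+\infty)$;
\item[(H2)] $U''(y)\sim-\kappa y^n$ as $y\to0$, for some $\kappa>0$ and some integer $n\ge0$;
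\item[(H3)] as $y\to+\infty$, the length $\ell=\big((1-U)/|U''|\big)^{1/2}$ stays bounded and $\ell'\to0$.
\end{itemize}
These assumptions hold for $1-e^{-y}$ (with $n=0$), for $\tanh y$ and the error function ($n=1$), and for the Blasius profile ($n=2$). For wave numbers of order $\nu$ or less, and only there, we use the scale invariant condition
\beq\label{condP}
I(U):=2\int_0^{\infty}y\,\frac{1-U}{U'}\,\Big[\Big(\frac{U'''}{U'}\Big)'\Big]_-\,dy<1,\qquad [x]_-=\max(-x,0).
\eeq
We check in section \ref{verylong} that the four examples satisfy it.

\begin{theorem}\label{main}
Assume (H1)--(H3) and let $0<\theta<1$. There exist $K>0$, an absolute constant $N$ and, for $\nu$ small enough, numbers $\alpha_-(\nu)<\alpha_+(\nu)$ such that the following holds for every $\alpha\ge K\nu$.
\begin{itemize}
\item[i)] The spectrum of $L_\alpha$ in $\{\Re\lambda\ge-\theta\nu\alpha^2\}$ is either empty or reduced to one algebraically simple eigenvalue $\lambda(\alpha,\nu)$.

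\item[ii)] $L_\alpha$ has spectrum in $\{\Re\lambda\ge0\}$ if and only if $\alpha_-\le\alpha\le\alpha_+$. We have $\Re\lambda>0$ on $(\alpha_-,\alpha_+)$, whereas $\Re\lambda=0$ and $\mp\partial_\alpha\Re\lambda>0$ at $\alpha_\pm$.

\item[iii)] Let $P_{\alpha,\nu}$ be the spectral projection on $\lambda(\alpha,\nu)$, or $0$ if there is no such eigenvalue. Then $\|P_{\alpha,\nu}\|\le\nu^{-N}$ and, for all $t\ge0$,
\beq\label{decay}
e^{-\nu\alpha^2t}\le\big\|e^{tL_\alpha}(1-P_{\alpha,\nu})\big\|_{L^2\to L^2}\le\nu^{-N}e^{-\theta\nu\alpha^2t}.
\eeq
\end{itemize}
Moreover, as $\nu\to0$,
\beq\label{branches}
\alpha_-\sim\tau_0^{3/4}\nu^{1/4},\qquad
\alpha_+\sim\Big(\frac{\nu}{2\pi^2\kappa^2}\Big)^{\frac1{2n+6}},\qquad
\Lambda(\nu):=\max_\alpha\Re\lambda\sim C_1\nu^{1/2},
\eeq
where $\tau_0$ and $C_1$ are universal positive constants, and $\Re\lambda\sim\sqrt{\nu/2}$ for $\alpha_-\ll\alpha\ll\alpha_+$.

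If (\ref{condP}) also holds, then i) and ii) are true for every $\alpha>0$.
\end{theorem}

\begin{corollary}\label{coro}
Assume (H1)--(H3). For small $\nu$ and all $t\ge0$, the norm on $L^2(\rit\times\rit_+)$ of the solution operator of (\ref{NS}) lies between $e^{\Lambda(\nu)t}$ and $2\nu^{-N}e^{\Lambda(\nu)t}$.
\end{corollary}

The asymptotics (\ref{branches}) are those of the formal theory \cite{DR}. In particular $\alpha_+$ is of order $\nu^{1/10}$ for the Blasius profile. The Corollary shows that nothing has a larger growth rate than the Tollmien Schlichting waves. A property of this kind is taken as an assumption in \cite{GN}.

The lower bound in (\ref{decay}) comes from data located far from the wall, which are only transported and diffused. Hence the faster rates $\nu^{1/3}\alpha^{2/3}$ and $\nu^{1/2}$ stated for the remainder in \cite[Theorem 1.1]{BG} cannot hold for general $L^2$ data.

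Two points are left open. We do not optimize $N$, and we do not know whether (\ref{condP}) can be dropped. Without (\ref{condP}), the growth rate for $\alpha\le K\nu$ is still at most $2K\nu$.

\medskip

Section 2 sets up the Orr Sommerfeld equation. Section 3 uses an energy method to exclude all wave speeds which are not small, including those close to the essential spectrum. Small wave speeds are treated in sections 4 and 5 through the transposed equation. That equation has the exact solution $1$ when $\alpha=0$, so that one Neumann series replaces the Rayleigh--Airy iteration of \cite{GGN}. Section 6 analyzes the dispersion relation and proves the Theorem. The Appendix proves, by an explicit finite computation, that the limiting dispersion relation has a single neutral point.

\subsubsection*{Notations}

We write $\langle z\rangle=1+|z|$ and $\|\cdot\|$ for the norm of $L^2(\rit_+)$. From now on $\Delta=\partial_y^2-\alpha^2$ and $|\nabla\phi|^2=|\phi'|^2+\alpha^2|\phi|^2$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $U$ and $\theta$. In $\nu^{-C}$ the exponent is absolute. We denote by $X$ the space of continuous functions with $\|\psi\|_X=\sup|\psi(y)|/\langle y\rangle<\infty$.

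\section{Orr Sommerfeld equations}

\begin{lemma}\label{tail}
As $y\to+\infty$ we have $U'\sim(1-U)/\ell$ and $\ell=(1-U)^{o(1)}$. There is $\beta>0$ such that $1-U$, $U'$, $U''$ and $U'''$ are $O(e^{-4\beta y})$.
\end{lemma}

\begin{proof}
In the variable $s=\int_1^y\ell^{-1}$, which tends to infinity, $p=\ell U'/(1-U)$ solves $dp/ds=p^2+\ell'p-1$. Since $p$ neither vanishes nor blows up, $p\to1$. Thus $(\log(1-U))'\sim-1/\ell$, whereas $(\log\ell)'=o(1/\ell)$. The rest follows from $U''=-(1-U)/\ell^2$.
\end{proof}

Let $\phi$ be the stream function, so that $\|v_\alpha\|=\|\nabla\phi\|$, and let $\omega=\Delta\phi$. We set
$$
\lambda=-i\alpha c-\nu\alpha^2,\qquad c=c_r+ic_i,\qquad \delta=(\nu/\alpha)^{1/3},\qquad \Airy=U-c+i\delta^3\partial_y^2 .
$$
Note that $\alpha\ge K\nu$ with $K$ large means that $\delta$ is small. The resolvent equation is the Orr Sommerfeld equation
\beq\label{OS}
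\Orr\,\phi:=\Airy\,\omega-U''\phi=F,\qquad\phi(0)=\phi'(0)=0 .
\eeq
For $c_i>0$, the operator $\Orr:H^2_0\to H^{-2}$ is a compact perturbation of the coercive operator obtained with $U=1$. It is therefore Fredholm of index $0$, and the spectrum in this region consists of eigenvalues.

Testing (\ref{OS}) with $e^{-\alpha y}$ and with $\bar\phi$, and using $\int e^{-\alpha y}\omega=0$, we get
\beq\label{wall}
-i\delta^3\big(\omega'(0)+\alpha\omega(0)\big)=\int e^{-\alpha y}(2\alpha U'\phi+F),
\eeq
\beq\label{energy}
\int(U-c)|\nabla\phi|^2-\int U'\phi\bar\phi'-i\delta^3\|\nabla\phi'\|^2=-\int F\bar\phi .
\eeq
The real part of $-\int U'\phi\bar\phi'$ is $\frac12\int U''|\phi|^2\le0$. By $yU'\le1$ and Hardy's inequality, its modulus is at most $\min(2,1/(2\alpha))\|\nabla\phi\|^2$. The numerical range of $L_\alpha$ thus lies in $\{-2\le c_r\le3,\ c_i\le2\}$, and
\beq\label{trivial}
\|e^{tL_\alpha}\|\le\exp\big[(\min(2\alpha,1/2)-\nu\alpha^2)t\big].
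\eeq
So it is enough to study
\beq\label{range}
(1-\theta)(\alpha\delta)^3\le1,\qquad|c|\le5,\qquad c_i\ge(1-\theta)\delta^3\alpha^2 .
\eeq
The last condition means $\Re\lambda\ge-\theta\nu\alpha^2$.

Let ${\cal R}(c)$ be the norm of $\Orr^{-1}$ on $L^2$. By (\ref{energy}), $\Orr+i/\delta$ is coercive on $H^2_0$. If $B$ is its inverse, then $\Orr^{-1}=B+i\delta^{-1}B^2-\delta^{-2}B\,\Orr^{-1}B$. Hence, under (\ref{range}) and for $\alpha\ge\nu$,
\beq\label{resolv}
\|(\lambda-L_\alpha)^{-1}\|\le\nu^{-C}\big(1+{\cal R}(c)\big).
\eeq

\section{Wave speeds away from zero}

\begin{proposition}\label{away}
Let $\sigma>0$ be small enough, depending on $n$. If $\delta$ is small, (\ref{range}) holds and $|c|\ge\delta^\sigma$, then every solution of (\ref{OS}) satisfies $\|\omega\|\le\delta^{-4}(1+\alpha^{-2})\|F\|$. In particular ${\cal R}(c)\le\nu^{-C}$.
\end{proposition}

\Remark The multiplier used below is a truncation of Arnold's quadratic form \cite{Arnold}, written in the frame of the outer flow. Weights involving $1/U''$ were used for concave boundary layers in \cite{GMM}.

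\begin{proof}
In this proof $f\preceq g$ means $|f|\lesssim\delta^{-M\sigma}g$, with $M$ depending only on $n$. Let $h=\delta^\sigma/10$. Let $0\le\chi\le1$ be a cutoff at scale $h$, equal to $0$ on $[0,h]$ and to $1$ on $[2h,\infty)$. If the estimate fails, we may normalize a solution so that
\beq\label{norma}
\delta^{-3}c_i\|\nabla\phi\|^2+\|\chi\ell\omega'\|^2+\|\omega\|^2=1,\qquad(1+\alpha^{-2})\|F\|\le\delta^4 .
\eeq
Since $\|\omega\|^2=\|\phi''\|^2+2\alpha^2\|\phi'\|^2+\alpha^4\|\phi\|^2$, we have $|\phi'|\le y^{1/2}$ and $|\phi|\le y^{3/2}$. The equation gives $\|\omega''\|\lesssim\delta^{-3}$, and by interpolation
\beq\label{glob}
\|\omega'\|\lesssim\delta^{-3/2},\qquad|\omega(0)|\lesssim\delta^{-3/4}.
\eeq
Define $Y$ by $1-U(Y)=\delta$. By Lemma \ref{tail} and (H2), $Y\preceq1$, and on $[2h,Y]$ the functions $\ell^{\pm1}$ and all ratios between $1-U$, $U'$ and $|U''|$ are $\preceq1$. Hence
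\beq\label{loc}
\|\omega'\|_{L^2(2h,Y)}\preceq1,\qquad\hbox{and}\qquad\omega\preceq1,\quad\omega'\preceq\delta^{-3/2}\quad\hbox{on }[2h,Y].
\eeq

\noindent{\it Step 1: part of the vorticity lies in a fixed interval.}
Let $g=(1-\chi^2)(1-U)/(U-c)$. We multiply (\ref{OS}) by $\chi^2\ell^2\bar\omega-\bar\phi-g\bar\phi$ and take the imaginary part. The inviscid cross terms add up to $2\Re\int\chi^2(1-U)\phi\bar\omega$ and disappear. We are left with
\begin{multline*}
c_i\int\Big(\chi^2\ell^2|\omega|^2+|\nabla\phi|^2+\frac{(1-\chi^2)(1-U)|U''|}{|U-c|^2}|\phi|^2\Big)
+\delta^3\big(\|\chi\ell\omega'\|^2+\|\omega\|^2-\alpha^2\|\nabla\phi\|^2\big)\\
=-\delta^3\Re\int\big(2\chi\ell(\chi\ell)'\omega'\bar\omega+\omega(g\bar\phi)''\big)-\Im\int F(\chi^2\ell^2\bar\omega-\bar\phi-g\bar\phi).
\end{multline*}
By (\ref{range}), (\ref{norma}) and $\alpha\|\nabla\phi\|\le\|\omega\|$, the left hand side is at least $(1-\theta)\delta^3/2$. The last term is $\preceq\delta^4$. Fix $Y_0\ge1$ such that $|\ell'|\le(1-\theta)/8$ on $[Y_0,\infty)$. We obtain
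\beq\label{step1}
1\preceq\|\omega\|_{L^2(0,Y_0)} .
\eeq

\noindent{\it Step 2: the stream function is small.} We claim that
\beq\label{step2}
\delta^3\omega'(0)\preceq\delta^{7/8},\qquad\hbox{and}\qquad\phi\preceq\delta^{1/8}\quad\hbox{on }[0,Y_0+1].
\eeq
If $c_i\ge\delta$ or $c_r\ge1+\delta$, then $\|\nabla\phi\|\le\delta$, by (\ref{norma}) or by the real part of (\ref{energy}). If $\alpha\ge\delta^{-3/5}$, then $|\phi|\lesssim\alpha^{-3/2}$. In these three cases $|\phi|\lesssim\delta^{9/10}\langle y\rangle$, and (\ref{step2}) follows from (\ref{wall}) and (\ref{glob}).

We may thus assume $c_i\le\delta$, $c_r\le1+\delta$ and $\alpha\le\delta^{-3/5}$. Then $|c_r|\ge9h$. Set
$$
W=U-c_r,\qquad p=(U-c)\phi'-U'\phi+i\delta^3\omega' .
$$
When $c_r>0$ we choose a point $y_*$ such that $W<0$ on $[0,y_*]$ and $p(y_*)\preceq\delta^{9/10}$. If $c_r>1-\delta^{9/10}$, we define it by $1-U(y_*)=2\delta^{9/10}$ and use (\ref{loc}). Otherwise let $U(y_c)=c_r$. We test (\ref{OS}) with a bump function of integral one supported in $[y_c-\delta,y_c]$. With (\ref{loc}) this gives
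\beq\label{phic}
U'(y_c)\phi(y_c)\preceq\delta,
\eeq
and $y_*=y_c-\delta$ is suitable.

We use positive decreasing solutions of $(W^2\zeta')'=\alpha^2W^2\zeta$ on two kinds of intervals $J$.
\begin{itemize}
\item On $J=[0,y_*]$ we impose $\zeta'(y_*)=0$. Then $b=-\zeta'/\zeta$ satisfies $b'\ge b^2-\alpha^2$, so $b\le\alpha$. Hence $\|\nabla\zeta\|_{L^2(y,y_*)}\preceq\alpha\zeta(y)$.
\item On $J=[0,\infty)$ if $c_r<0$, or on $J=(y_c,\infty)$, we take the decaying solution. It minimizes $\int_y^\infty W^2|\nabla\zeta|^2$ for given $\zeta(y)$. Comparison with an exponential gives $\|\nabla\zeta\|_{L^2(y,\infty)}\lesssim\alpha^{1/2}\zeta(y)/W(y)$.
\end{itemize}
Let $\Pi=p-W\phi\,\zeta'/\zeta$. Direct computations give
$$
(\zeta\Pi)'=i\delta^3\zeta'\omega'-ic_i(\zeta'\phi'+\alpha^2\zeta\phi)+\zeta F,\qquad
\Big(\frac\phi{W\zeta}\Big)'=\frac{\Pi+ic_i\phi'-i\delta^3\omega'}{W^2\zeta}.
$$
We integrate the first identity from $y$ to the right end of $J$. By (\ref{norma}) and (\ref{glob}), its right hand side contributes $O(\delta^{3/2}\|\nabla\zeta\|)$. Thus $\Pi\preceq\delta^{9/10}/|W|$ on $J$. At $y=0$ this is the first part of (\ref{step2}).

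Let $[y_1,y]\subset J\cap[0,Y_0+3]$ be an interval on which $|W|\gtrsim\delta^{1/4}$. As $\zeta$ decreases, the second identity gives
\beq\label{propag}
(\phi/W)(y)\preceq|\phi/W|(y_1)+\delta^{1/8}.
\eeq
With $y_1=0$ this proves (\ref{step2}), unless $y_c$ exists and $y_c\le Y_0+2$. In that case it bounds $\phi/W$ up to $y_c-\delta^{1/4}$. By (\ref{phic}) and $\|\phi''\|\le1$, we have $\phi\preceq\delta^{1/4}$ for $|y-y_c|\le\delta^{1/4}$, and
$$
(\phi/W)(y_c\pm\delta^{1/4})-\phi'(y_c)/U'(y_c)\preceq\delta^{1/8}.
$$
We then apply (\ref{propag}) with $y_1=y_c+\delta^{1/4}$, which completes the proof of (\ref{step2}).

\medskip\noindent{\it Step 3: conclusion.}
We multiply (\ref{OS}) by $\chi_0\bar\omega$, where $\chi_0\ge0$ equals $1$ on $[0,3h]$ and vanishes beyond $4h$. By (\ref{glob}) and (\ref{step2}), the boundary term $\delta^3\omega'(0)\bar\omega(0)$ is $\preceq\delta^{1/8}$, and so
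$$
\int\chi_0\big((c-U)|\omega|^2+i\delta^3|\omega'|^2\big)\preceq\delta^{1/8}.
$$
Since $c_i\ge0$ and $U\le4h\le2|c|/5$ on the support, $\int_0^{3h}|\omega|^2\preceq\delta^{1/8}$.

Next we multiply (\ref{OS}) by $\overline{(U-c)\omega}$ times a cutoff supported in $[2h,Y_0+1]$. This gives $\int_{3h}^{Y_0}|U-c|^2|\omega|^2\preceq\delta^{1/8}$. Using (\ref{loc}) where $|U-c|\le\delta^{1/24}$, we find $\int_0^{Y_0}|\omega|^2\preceq\delta^{1/24}$. For small $\sigma$ this contradicts (\ref{step1}).
\end{proof}

We fix such a $\sigma$, with in addition $\sigma<1/(2n+6)$.

\section{Airy equation}

We turn to small wave speeds. In order to use Cauchy estimates we allow complex $\alpha$, hence complex $\delta$. With $\eps>0$ small and fixed, and $|\delta|$ small, we assume
\beq\label{small}
|c|\le10|\delta|^\sigma,\qquad c_i\ge-\eps|\delta|,\qquad|\arg\alpha|\le\eps .
\eeq
We introduce
$$
a(z)=\frac{Ai(-e^{i\pi/6}z)}{Ai(0)},\qquad V(z)=\int_{-\infty}^za,\qquad H(z)=\frac{ia'(z)}{V(z)} .
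$$
Thus $a''=-iza$, and $1-H(z)/z$ is the Tietjens function. Let
$$
z=c/\delta,\qquad d=|\delta|\langle z\rangle^{-1/2},\qquad w(y)=\frac{a(z-y/\delta)}{\delta V(z)} .
$$
Then $(y-c)w+i\delta^3w''=0$. Lemma \ref{airyfacts} gives
\beq\label{w}
\int_0^\infty w=1,\qquad|w(y)|\lesssim d^{-1}e^{-y/(Cd)},\qquad\Big|\int_0^\infty e^{-\alpha y}w\Big|\gtrsim1\quad\hbox{if }0<\alpha\lesssim\delta^{-1}.
\eeq
For the last bound, note that the integral equals $1-\alpha\int e^{-\alpha y}V(z-y/\delta)V(z)^{-1}dy$, and that $|V(z-y/\delta)|\le e^{-y/(C\delta)}|V(z)|$.

\begin{lemma}\label{solver}
Assume (\ref{small}). For $\psi\in X$ there is a unique $\xi=S\psi\in X$ such that $\Airy\,\xi=\psi$ and $\xi'(0)=0$. It is holomorphic in $(c,\alpha)$ and, with $\varrho=|U-c|+|\delta|$,
$$
\|\varrho\xi\|_X+|\delta|^2\|\xi'\|_X\lesssim\|\psi\|_X .
$$
\end{lemma}

\begin{proof}
Suppose that the bound on $\varrho\xi$ fails. Then, along a sequence with $\delta\to0$, we have $\|\varrho\xi\|_X=1$ and $\|\psi\|_X\to0$. Choose $y_0$ with $\varrho|\xi|(y_0)\ge\langle y_0\rangle/2$ and set
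$$
\Xi(s)=\frac{\varrho(y_0)}{\langle y_0\rangle}\,\xi\Big(y_0+s\sqrt{|\delta|^3/\varrho(y_0)}\Big).
$$
A subsequence converges in $C^1_{loc}$ to a bounded nonzero function. The limit is defined either on $\rit$, or on a half line with a Neumann condition.

If $\varrho(y_0)/|\delta|\to\infty$, the limit solves $\Xi''=k\Xi$, with $|k|=1$ and $|\arg k|\le\pi/2+\eps$. This is impossible. Otherwise it solves an Airy equation, and boundedness at $+\infty$ forces it to be a multiple of a rescaled translate of $a$. Such a function is unbounded as $s\to-\infty$, and by Lemma \ref{airyfacts} its derivative never vanishes. This is again impossible.

The equation now gives $\|\xi''\|_X\lesssim|\delta|^{-3}\|\psi\|_X$, and the bound on $\xi'$ follows by interpolation. Existence follows from uniqueness, because the problem is a compact perturbation of the invertible problem with $U=1$.
\end{proof}

\begin{lemma}\label{two}
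Let $\xi=S\psi$, and let $k$ be locally Lipschitz with $k(0)=0$ and $|k'(s)|\le e^{\beta s}$. Then
\beq\label{trace}
-\delta H(z)\,\xi(0)=\int_0^\infty w\psi+O(d\|\psi\|_X),
\eeq
\beq\label{inviscid}
\Big|\int_0^\infty kU''\Big(\xi-\frac\psi U\Big)\Big|\lesssim(|c|+|\delta|)\log\frac1{|\delta|}\;\|\psi\|_X .
\eeq
\end{lemma}

\begin{proof}
Two integrations by parts give $\int w\psi=\int(U-y)w\xi+i\delta^3w'(0)\xi(0)$. We have $i\delta^3w'(0)=-\delta H(z)$ and $|(U-y)\xi|\lesssim y^2\langle y\rangle|\delta|^{-1}\|\psi\|_X$. With (\ref{w}) this proves (\ref{trace}).

In (\ref{inviscid}), the interval $[0,|\delta|]$ contributes $O(|\delta|\,\|\psi\|_X)$. Beyond it we write $\xi-\psi/U=(c\xi-i\delta^3\xi'')/U$. The function $kU''/U$ is $O(e^{-2\beta s})$ and its derivative is $O(e^{-2\beta s}/s)$. We integrate the term with $\xi''$ by parts once and apply Lemma \ref{solver}.
\end{proof}

\section{Construction of the slow solution}

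We work with the transposed equation, whose inverse has the same norm ${\cal R}(c)$:
\beq\label{transp}
\Delta\psi=U''\xi+F,\qquad\psi=\Airy\,\xi,\qquad\xi\in H^2_0 .
\eeq
If $F\in L^2$, then $\psi\in H^2$ and $\xi=S\psi$. Let $G_\alpha$ be the Dirichlet inverse of $-\Delta$. Its kernel lies between $0$ and $\min(y,s,1/\alpha)$ and is $1$-Lipschitz in $s$. We have
\beq\label{rep}
\psi=\psi(0)e^{-\alpha y}-G_\alpha(U''\xi+F),\qquad c_i\|\xi\|\le\|\psi\| .
\eeq
So, under (\ref{range}), an estimate $\|\psi\|_X\le B\|F\|$ implies ${\cal R}(c)\le\nu^{-C}(1+B)$.

\subsection{Wave numbers away from zero}

\begin{proposition}\label{short}
Let $\alpha_1>0$. If $\nu$ is small, $\alpha\ge\alpha_1$, $|c|\le\delta^\sigma$ and (\ref{range}) holds, then ${\cal R}(c)\le\nu^{-C}$.
\end{proposition}

\begin{proof}
We show that $\|\psi\|_{L^\infty}\lesssim\|F\|$. If not, there is a sequence with $\nu\to0$, $\|\psi\|_{L^\infty}=1$ and $\|F\|\to0$. By Lemma \ref{solver}, $|G_\alpha(U''\xi)(y)|\lesssim y\log(1/\delta)$. We insert (\ref{rep}) in (\ref{trace}) and use $\xi(0)=0$ and (\ref{w}). This gives $\psi(0)\to0$. By (\ref{inviscid}), uniformly in $y$,
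$$
\psi=G_\alpha(|U''|\psi/U)+o(1).
$$
The kernel is dominated by $s|U''|/U\in L^1$, and tends to $0$ as $y\to\infty$ or $\alpha\to\infty$. Hence $\alpha$ stays bounded, and a subsequence converges uniformly to a nonzero solution of $\psi=G_\alpha(|U''|\psi/U)$. But $G_\alpha|U''|=U-\alpha^2G_\alpha U<U$ for $y>0$. Therefore
$$
\int|U''||\psi|\le\int\frac{|U''||\psi|}U\,G_\alpha|U''|<\int|U''||\psi|,
$$
a contradiction.
\end{proof}

\subsection{Long waves}

Let ${\cal K}_\alpha f(y)=\int_y^\infty\alpha^{-1}\sinh(\alpha(s-y))f(s)\,ds$, and set
$$
T\psi={\cal K}_\alpha(U''S\psi),\qquad T_0\psi={\cal K}_0(U''\psi/U),\qquad\eps_1=|\alpha|+(|c|+|\delta|)\log(1/|\delta|).
$$
The Volterra operator $T_0$ has a kernel bounded by $s|U''|/U$, so $1-T_0$ is invertible on $X$. By (\ref{inviscid}), $\|T-T_0\|_{X\to X}\lesssim\eps_1$ when $|\alpha|\le\beta$. Under (\ref{small}), and for $|\alpha|\le\alpha_1$ small, we can thus define the slow solution and the dispersion function
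$$
\psi_s=(1-T)^{-1}\big[(1-c)e^{-\alpha y}\big],\qquad\xi_s=S\psi_s,\qquad E(c,\alpha)=\delta H(c/\delta)\,\xi_s(0).
$$

\begin{proposition}\label{evans}
The function $E$ is holomorphic, and
\beq\label{disp}
E=\delta H(c/\delta)-\alpha\big(1+O(\eps_1)\big).
\eeq
For real $\alpha$ and under (\ref{range}), the eigenvalues are the zeros of $E$, their eigenspaces have dimension one, and ${\cal R}(c)\le\nu^{-C}(1+|E|^{-1})$.
\end{proposition}

\begin{proof}
We have $S(U-c)=1$ and ${\cal K}_0U''=U-1$. Hence $\psi_1=\psi_s-(U-c)$ solves
$$
(1-T)\psi_1=g:=(1-c)(e^{-\alpha y}-1)+({\cal K}_\alpha-{\cal K}_0)U'' .
$$
Here $\|g\|_X\lesssim|\alpha|$, $g(0)=O(\alpha^2)$, and $Tg=-\alpha T_0y+O(\alpha\eps_1)$ in $X$. Writing $\psi_1=g+(1-T)^{-1}Tg$, we get $\psi_1(0)=\alpha(\psi_0(0)+O(\eps_1))$, where $\psi_0=-(1-T_0)^{-1}y$.

Since $U\psi_0''=U''\psi_0$, the quantity $U\psi_0'-U'\psi_0$ is constant. It equals $-1$ at infinity. As $\psi_0'=O(|\log y|)$ near $0$, this gives $\psi_0(0)=1$. Differentiating $\psi_1=g+T\psi_1$ as well, we obtain
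\beq\label{psi1}
\|\psi_1\|_X\lesssim|\alpha|,\qquad|\psi_1'|\lesssim|\alpha|\log(1/|\delta|),\qquad\psi_1(0)=\alpha(1+O(\eps_1)).
\eeq
Now $\xi_s=1+S\psi_1$, so (\ref{disp}) follows from (\ref{trace}) and (\ref{w}).

Let $\alpha$ be real and $c_i>0$. Then $\psi_s\in L^2$, so $\xi_s\in H^2$ by the Lax--Milgram lemma and the uniqueness in Lemma \ref{solver}. If $E=0$, then $\xi_s$ solves (\ref{transp}) with $F=0$. Conversely, for any solution of (\ref{transp}), $\psi-T\psi+G_\alpha F$ is bounded and annihilated by $\Delta$. Hence $\psi=b\psi_s-(1-T)^{-1}G_\alpha F$ for some constant $b$. The condition $\xi(0)=0$ reads $b\,\xi_s(0)=[S(1-T)^{-1}G_\alpha F](0)$, which gives the remaining claims.
\end{proof}

\subsection{Comparison with Rayleigh equation}

When $\alpha\gg\delta$, (\ref{disp}) is too crude to give the sign of $c_i$. We refine it as follows.

\begin{proposition}\label{upper}
There exist $\eps_2>0$ and $A$ with the following property. Let $\nu$ be small, $A\delta\le\alpha\le2\delta^\sigma$ and $\eta=\delta/\alpha+\alpha^{1/4}$. Then there is a complex number $c(\alpha)$ such that
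\beq\label{lowerE}
|E(c,\alpha)|\gtrsim\min\big(\delta,|c-c(\alpha)|\big)
\eeq
whenever $|c-\alpha|\le\eps_2\alpha$ and $c_i\ge0$, and such that
\beq\label{growth}
\alpha\,\Im c(\alpha)=\sqrt{\nu/2}\,(1+O(\eta))-\pi\kappa\alpha^{n+3}(1+O(\eta)).
\eeq
If $\Im c(\alpha)\ge0$, then $c(\alpha)$ is a simple zero of $E$, and along the branch of zeros through it
\beq\label{growth2}
\alpha\,\partial_\alpha(\alpha\,\Im c)=O(\eta\nu^{1/2})-(n+3)\pi\kappa\alpha^{n+3}(1+O(\eta)).
\eeq
\end{proposition}

\Remark We pass below the critical point, following Lin's classical rule \cite{DR}. Analyticity of $U$ is not needed, because the critical point is so close to the wall that $U$ can be replaced there by a Taylor polynomial.

\begin{proof}
Fix such a wave number $\alpha_0$. Let $\delta_0=(\nu/\alpha_0)^{1/3}$ and $d_0=\nu^{1/2}/\alpha_0$. Then $\nu^{1/3}\le\delta_0\le\nu^{1/4}$, $\delta_0^3=d_0^2\alpha_0$ and $d_0\le\eta\alpha_0$. We let $(c,\alpha)$ vary in the polydisc $|c-\alpha_0|,|\alpha-\alpha_0|\le2\eps_2\alpha_0$, on which $\eps_1\lesssim\alpha_0^{1/2}$.

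\medskip\noindent{\it Step 1: change of profile and of contour.}
Using a cutoff at scale $\alpha_0$, we define $\tilde U$, equal to a Taylor polynomial of $U$ at $0$ on $[0,4\alpha_0]$ and to $U$ beyond $5\alpha_0$. As $\alpha_0\le2\nu^{\sigma/4}$, a fixed degree larger than $n+2$ ensures $\|U-\tilde U\|_{C^3}\le\nu^{10}$. Since $\|S\|\lesssim\nu^{-1/3}$, the corresponding slow solution satisfies
\beq\label{perturb}
\tilde\xi_s(0)=\xi_s(0)+O(\nu^9)\qquad\hbox{whenever (\ref{small}) holds.}
\eeq

Let $\Gamma$ be the curve $s-i\eps\alpha_0\chi(s/\alpha_0)$, $s\ge0$, where $\chi\ge0$ is smooth, supported in $(1/2,2)$, with $\chi(1)=1$ and $|\chi'|\le4$. Let $W=\tilde U-c$. If $\eps_2$ is small, then on $\Gamma$, in the whole polydisc,
$$
|W|\gtrsim\min(|y|+\alpha_0,1),\qquad-\pi-\eps\le\arg W\le\eps .
$$
For large $A$, Lemma \ref{solver} therefore holds along $\Gamma$. Indeed only the constant coefficient limit occurs in its proof, now with $|\arg k|\le\pi/2+O(\eps)$. The proofs of (\ref{inviscid}) and (\ref{psi1}) are unchanged, with integrals taken along $\Gamma$. We obtain a slow solution on $\Gamma$, holomorphic in the whole polydisc.

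When (\ref{small}) holds, the slow solution on $\rit_+$ solves on $[0,4\alpha_0]$ a regular equation with polynomial coefficients. It thus continues analytically to $\Gamma$, where it coincides with the new solution by uniqueness. So we have extended $\tilde\xi_s(0)$ to the polydisc.

\medskip\noindent{\it Step 2: expansion along $\Gamma$.}
We repeat the construction with $S$ replaced by multiplication by $1/W$. This operator also maps $W$ to $1$, and it satisfies (\ref{inviscid}). We get a solution $\psi_R=W+\psi_1$ of Rayleigh equation $W\Delta\psi_R=\tilde U''\psi_R$, where the new $\psi_1$ satisfies (\ref{psi1}). Let $\xi_R=\psi_R/W$. Then $\xi_R'=O(\alpha_0^{-1})$ and $W\Delta\xi_R+2\tilde U'\xi_R'=0$. Hence
$$
\|\xi_R''\|_X\lesssim\alpha_0^{-2},\qquad\xi_R'(0)=-\alpha c^{-2}\big(1+O(\alpha_0^{1/2})\big).
$$
Let $\mu=e^{-i\pi/4}c^{1/2}\delta^{-3/2}$. Then $i\delta^3\mu^2=c$, and $\Re\mu$ and $|\mu|$ are of order $1/d_0$. The function $\xi_{app}=\xi_R+\xi_R'(0)\mu^{-1}e^{-\mu y}$ satisfies the Neumann condition, and
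$$
\psi_{app}:=\Airy\,\xi_{app}=\psi_R+i\delta^3\xi_R''+\xi_R'(0)\mu^{-1}\tilde Ue^{-\mu y}=\psi_R+O(d_0^2/\alpha_0)\quad\hbox{in }X .
$$
Moreover $T\psi_{app}={\cal K}_\alpha(\tilde U''\xi_{app})=\psi_R-(1-c)e^{-\alpha y}+O(d_0^3/\alpha_0)$. Inverting $1-T$, we get $\|\tilde\psi_s-\psi_{app}\|_X\lesssim d_0^2/\alpha_0$. By Lemma \ref{solver},
$$
c\,\tilde\xi_s(0)=c\,\xi_{app}(0)+O(d_0^2/\alpha_0)=-\psi_R(0)-\frac\alpha{c\mu}\big(1+O(\eta)\big).
$$
Here $-\psi_R(0)=c-\alpha+O(\alpha_0^{3/2})$. By Cauchy's estimate, both $-\psi_R(0)$ and $c\,\tilde\xi_s(0)$ have $c$-derivative $1+O(\eta)$ on $|c-\alpha_0|\le\eps_2\alpha_0$. For $|\alpha-\alpha_0|\le\eps_2\alpha_0/2$ each of them has exactly one zero in this disc. These zeros $c_R(\alpha)$ and $\tilde c(\alpha)$ are holomorphic, and
\beq\label{ctilde}
c_R=\alpha+O(\alpha_0^{3/2}),\qquad\alpha(\tilde c-c_R)=e^{i\pi/4}\nu^{1/2}(1+O(\eta)),\qquad\alpha\,\partial_\alpha[\alpha(\tilde c-c_R)]\big|_{\alpha_0}=O(\eta\nu^{1/2}).
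\eeq

\noindent{\it Step 3: the inviscid damping.}
Let $c$ and $\alpha$ be real, and let $W(y_c)=0$. On $(y_c,\infty)$ the function $\psi_R$ is real, and $\psi_1$ solves its Volterra equation along the real axis. The kernel is bounded there, since $|s-y|\lesssim W(s)$ for $y_c<y<s\le1$. Thus $\psi_1'=O(\alpha_0|\log(y-y_c)|)$ on $(y_c,2\alpha_0]$. Together with (\ref{psi1}) along $\Gamma$, this gives $\psi_R(y_c)=\alpha(1+O(\alpha_0^{1/2}))$.

The leading singular term of $\psi_R$ at $y_c$ is $(\tilde U''\psi_R/\tilde U')(y_c)\,(y-y_c)\log(y-y_c)$. Passing below $y_c$ adds $-i\pi$ to the logarithm. The quantity $\Im(\psi_R\bar\psi_R')$, which is constant on $[0,y_c)$, therefore equals $\pi(\tilde U''\psi_R^2/\tilde U')(y_c)$. For $m(c)=\psi_R(0)/\psi_R'(0)$ we deduce that
$$
\Im m(c)=-\pi\kappa c^n\alpha^2\big(1+O(\alpha_0^{1/2})\big).
$$
For complex $c$ we have $\partial_cm=-1+O(\alpha_0^{1/2})$, so $m(\Re c_R)=i\,\Im c_R\,(1+O(\alpha_0^{1/2}))$. Hence, for real $\alpha$,
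$$
e(\alpha):=\Im c_R(\alpha)+\pi\kappa\alpha^{n+2}=O(\alpha_0^{n+5/2}).
$$
Cauchy's estimates give $e^{(j)}=O(\alpha_0^{-j})$ for every $j$, on an interval of length of order $\alpha_0$. Interpolating with $j$ large, we get $\alpha_0e'(\alpha_0)=O(\alpha_0^{n+9/4})$. With (\ref{ctilde}), this proves (\ref{growth}) and (\ref{growth2}) for $\tilde c$.

\medskip\noindent{\it Step 4: return to $U$.}
If $\Im\tilde c(\alpha_0)<-\eps\delta_0/2$, we set $c(\alpha_0)=\tilde c(\alpha_0)$, and (\ref{lowerE}) follows from (\ref{perturb}). Otherwise (\ref{perturb}) holds for $|\alpha-\alpha_0|,|c-\tilde c(\alpha)|\le\eps\delta_0/10$. By Rouch\'e's theorem $E$ has there a simple zero $c(\alpha)=\tilde c(\alpha)+O(\nu^9)$, and (\ref{lowerE}) holds again. Finally $\partial_\alpha(c-\tilde c)=O(\nu^8)$ at $\alpha_0$, by Cauchy's estimate.
\end{proof}

\section{Discussion of the dispersion relation}

\subsection{Marginal stability curves}

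Let $K\nu\le\alpha\le\alpha_1$, $|c|\le\delta^\sigma$ and $c_i\ge0$. With $\tau=\alpha/\delta$ we have $\alpha=\tau^{3/4}\nu^{1/4}$ and $\alpha\delta=(\tau\nu)^{1/2}$, and (\ref{disp}) reads
$$
E/\delta=H(z)-\tau(1+O(\eps_1)).
$$
We take $\alpha_1$ small and $K$ large, so that $\eps_1\ll\eps_2$. We then take $\tau_1$ small, $A$ large, and finally $\nu$ small. Let $\tau_0$ and $z(\tau)$ be given by Proposition \ref{tietjens}. There are three regimes.

\medskip\noindent{\it Case $\tau\le\tau_1$.} Since $|H|\gtrsim1$, we have $|E|\gtrsim\delta$.

\medskip\noindent{\it Case $\tau_1\le\tau\le A$.} For $|z|\ge2A$ we have $|E|\gtrsim\delta$. On a complex neighborhood of the remaining compact set of $(z,\tau)$, the function $E/\delta$ converges uniformly to $H(z)-\tau$ as $\nu\to0$. Fix a small $\eps_3>0$. For $\tau\le\tau_0-\eps_3$ we get $|E|\gtrsim\delta$. For $\tau\ge\tau_0-\eps_3$, Rouch\'e's theorem gives a simple zero $c(\alpha)$ satisfying (\ref{lowerE}), and
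\beq\label{limit}
\nu^{-1/2}\Re\lambda\longrightarrow\tau^{1/2}\,\Im z(\tau)\qquad\hbox{in }C^1([\tau_0-\eps_3,A]).
\eeq
So $\Re\lambda$ vanishes exactly once, with a positive derivative, at a point $\alpha_-\sim\tau_0^{3/4}\nu^{1/4}$.

\medskip\noindent{\it Case $\tau\ge A$.} Since $H(z)=z+O(1)$, we have $|E|\gtrsim\delta$ unless $|c-\alpha|\le\eps_2\alpha$. This condition forces $\alpha\le2\delta^\sigma$, and Proposition \ref{upper} applies. Recall that $\Re\lambda=\alpha\Im c-\nu\alpha^2$, where $\nu\alpha^2=O(\eta\nu^{1/2})$. By (\ref{growth}), $\Re\lambda$ is positive at $\tau=A$. It is negative at $\alpha=2\delta^\sigma$, by the choice of $\sigma$. At any zero of $\Re\lambda$,
$$
\pi\kappa\alpha^{n+3}=\sqrt{\nu/2}\,(1+O(\eta)),
$$
and so $\partial_\alpha\Re\lambda<0$ by (\ref{growth2}). Hence there is exactly one zero $\alpha_+$. At this point $\eta\to0$ as $\nu\to0$, which gives the asymptotics of $\alpha_+$.

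\medskip

Formula (\ref{growth}) also gives $\Re\lambda\sim\sqrt{\nu/2}$ for $\alpha_-\ll\alpha\ll\alpha_+$. By Lemma \ref{airyfacts}, $\tau^{1/2}\Im z(\tau)\to2^{-1/2}$ as $\tau\to\infty$. Letting $\nu\to0$ and then $A\to\infty$ in (\ref{growth}) and (\ref{limit}), we obtain the last part of (\ref{branches}), with
$$
C_1=\sup_{\tau\ge\tau_0}\tau^{1/2}\,\Im z(\tau).
$$

\subsection{Proof of Theorem \ref{main} for $\alpha\ge K\nu$}

We apply the previous results with $\theta_1=(1+\theta)/2$ in place of $\theta$. If $(1-\theta_1)\nu\alpha^2>1$, then (\ref{trivial}) gives the upper bound in (\ref{decay}) with $P_{\alpha,\nu}=0$. Otherwise (\ref{resolv}), Propositions \ref{away}, \ref{short} and \ref{evans}, and the three cases above show that, in the whole region (\ref{range}),
$$
\|(\lambda-L_\alpha)^{-1}\|\le\nu^{-C}\big(1+|\lambda-\lambda_*|^{-1}\big).
$$
Here $\lambda_*$ corresponds to $c(\alpha)$, and the last term is absent when $c(\alpha)$ has not been defined. If $\Re\lambda_*>-\theta_1\nu\alpha^2$, then $\lambda_*$ is a simple pole with a one dimensional eigenspace. It is thus an algebraically simple eigenvalue, and its projection has norm at most $\nu^{-C}$. This proves i), and ii) follows from the previous section.

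Choose $\theta'\in(\theta,\theta_1)$ such that the line $\Re\lambda=-\theta'\nu\alpha^2$ is at distance $\gtrsim\nu\alpha^2$ from $\lambda_*$. In Dunford's formula we take the contour formed by the segment $|c_r|\le4$ of this line and by the two half lines $c_r=\pm4$, $\Re\lambda\le-\theta'\nu\alpha^2$. The half lines are at distance at least $\alpha$ from the numerical range. For $t\ge1$ the integral is therefore at most $\nu^{-C}e^{-\theta'\nu\alpha^2t}$. A possible residue either equals $e^{\lambda_*t}P_{\alpha,\nu}$ or is at most $\nu^{-C}e^{-\theta\nu\alpha^2t}$. For $t\le1$ we use (\ref{trivial}). This proves the upper bound in (\ref{decay}).

For a test function $\varphi$, the stream functions $\varphi((y-j^2)/j)$ form a Weyl sequence for $c=1$ as $j\to\infty$. So $-i\alpha-\nu\alpha^2$ belongs to the spectrum of $L_\alpha$ restricted to $\ker P_{\alpha,\nu}$, which gives the lower bound. Corollary \ref{coro} follows by Plancherel's formula, using (\ref{trivial}) for $\alpha\le K\nu$.

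\subsection{Very long waves}\label{verylong}

The next Proposition completes the proof of Theorem \ref{main}.

\begin{proposition}
Assume (\ref{condP}). For $\nu$ small and $0<\alpha\le K\nu$, there is no eigenvalue with $c_i>0$.
\end{proposition}

\begin{proof}
Consider a sequence of eigenmodes with $\nu\to0$, normalized by $\|\omega\|_{L^\infty}=1$. Let $k=\alpha/\nu\le K$ and $\mu^2=ik(1-c)$, with $|\arg\mu|<\pi/4$. Then $\mu$ is bounded. As $|\phi|\le y^2e^{\alpha y}$,
$$
\omega''-\mu^2\omega=ik\big((U-1)\omega-U''\phi\big)=O(e^{-2\beta y}),\qquad\hbox{hence}\qquad\omega'+\mu\omega=O(e^{-2\beta y}).
$$
In particular $|\omega(y)|\le|\omega(y_1)|+Ce^{-2\beta y_1}$ for $y\ge y_1$. A subsequence therefore converges in $C^1_{loc}$ to a nonzero limit. By (\ref{wall}), the limit satisfies $\omega'(0)=0$.

If the limit of $\mu$ is not $0$, the limit of $\omega$ decays exponentially. The same holds if $\mu\to0$. Indeed $\int e^{-\alpha y}\omega=0$ gives $\omega(0)+\int e^{-\alpha y}(\omega'+\mu\omega)=0$, which becomes $\omega(+\infty)=0$. We thus obtain a nonzero solution $u=\phi'$ of the linearized Prandtl equation
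$$
u''=ik\big((U-c)u-U'\phi\big),\qquad\phi(0)=u(0)=0,\qquad u'\in L^1,\qquad k\ge0,\quad c_i\ge0 .
$$

Let $b=U''/U'$ and $Q=U'''/U'$. We use the unknown $g=u'-bu$ of Masmoudi and Wong \cite{MW}. It satisfies $g(0)\ne0$, $g'(0)=-b(0)g(0)$ and
$$
g''=ik(U-c)g-2b'g-Q'u .
$$
Let $v=U'\int_0^y|g|/U'$. Then $|u|\le v$, $v'-bv=|g|$ and $v(0)=v''(0)=0$. Moreover $v\le\|u'\|_{L^1}+\|u\|_{L^\infty}$, because $U'$ decreases and $|b|/U'=(1/U')'$. Kato's inequality gives $|g|''\ge-2b'|g|-|Q'|v$, that is
$$
(v''/U')'\ge-2[Q']_-\,v/U' .
$$
Let $M=\sup v(y)/y$, which is finite and positive. Then $-v''(y)\le2MU'(y)\int_0^ys[Q']_-/U'\,ds$. Since $v$ is bounded, $v'\to0$ along a sequence going to infinity. Integrating from infinity, we get $v'\le M\,I(U)$. Hence $M\le M\,I(U)$, a contradiction.
\end{proof}

For the exponential, error function and hyperbolic tangent profiles, $Q$ is nondecreasing and $I(U)=0$. Up to scaling, the Blasius profile is $U=f'$, where $f'''+ff''=0$, $f(0)=f'(0)=0$ and $f''(0)=0.4696\ldots$ Here $Q'=2ff'-f''$. Concavity gives $f\ge yU/2$ and $U\ge yU'$, so $[Q']_-/U'\le\max(1-y^2U,0)$. For $y^3\le3$ we have $U'\ge f''(0)e^{-f''(0)y^3/6}>1/3$. Therefore
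$$
I(U)\le2\int_0^{3^{1/3}}y\Big(1-\frac y3\Big)\Big(1-\frac{y^3}3\Big)dy=\frac35\,3^{2/3}-\frac13<0.92 .
$$
Assumption (H3) follows from $(1-U)/U'\sim1/f$. This gives $\ell\sim1/f$ and $2\ell'/\ell=f-U'/(1-U)-f'/f=o(f)$.

\section{Appendix: Airy and Tietjens functions}

Let $A_0(z)=\int_{e^{i\pi/6}z}^\infty Ai$. We use the following result of Romanov \cite{Romanov}, see also \cite[Lemmas 8.1 and 8.2]{CLWZ}: {\it in the half plane $\Im z\le0$, $A_0$ has no zero and $\Re(A_0'/A_0)\le-1/3$.}

\begin{lemma}\label{airyfacts}
Let $r=a'/a$ and $q=a/V$. If $\eps$ is small, then on $\{\Im z\ge-\eps\langle z\rangle\}$ the functions $a$, $a'$, $V$ do not vanish, and $|r|$, $|q|$, $\Re r$, $\Re q$ are comparable to $\langle z\rangle^{1/2}$. Moreover $H=irq=z-e^{i\pi/4}z^{-1/2}+O(z^{-2})$ as $|z|\to\infty$ in this set.
\end{lemma}

\begin{proof}
For large $|z|$, the classical expansions of $Ai$ and of its primitive give $r=e^{-i\pi/4}z^{1/2}-\frac1{4z}+O(z^{-5/2})$ and $q=r-\frac1{2z}+O(z^{-5/2})$. For $\Im z\ge0$, integration along a horizontal line gives $\Re(a'\bar a)(z)=\int_{-\infty}^z(|a'|^2+\Im z\,|a|^2)>0$. Also $V\ne0$ and $\Re q\ge1/3$ there, since $V(z)$ is a multiple of $A_0(-z)$. Continuity takes care of the remaining bounded set.
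\end{proof}

\begin{proposition}\label{tietjens}
There is $\tau_0>0$ such that the equation $H(z)=\tau$ has no root in $\{\Im z\ge0\}$ for $0\le\tau<\tau_0$, and exactly one root $z(\tau)$ there, which is simple, for $\tau\ge\tau_0$. We have $\Im z(\tau_0)=0$, $\Im z'(\tau_0)>0$, and $\Im z(\tau)>0$ for $\tau>\tau_0$.
\end{proposition}

\Remark The classical approximate values are $z(\tau_0)\approx2.297$ and $\tau_0\approx1.00$. They are not used in the proof.

\begin{proof}
For real $z$ we set
$$
\rho=|a|^2,\qquad J=\Im(a'\bar a),\qquad k+ig=a\bar V,\qquad f=\Re(a'\bar V)=|V|^2\,\Im H .
$$
The equation $a''=-iza$ gives
\beq\label{system}
J'=-z\rho,\qquad\rho'''=-4zJ,\qquad f'=zg+\rho'/2,\qquad g''=J-zk,\qquad k'=f+\rho .
\eeq

\noindent{\it Step 1: negative $z$.}
Let $V_2=\int_{-\infty}^zV$. Then $a'=-i(zV-V_2)$, whence $g=\frac12|V_2|^2-\int_{-\infty}^zs|V|^2ds$. So $g>0$ and $J>0$ for $z\le0$. Both $r$ and $q$ then lie in the open first quadrant, and $\Re H<0$.

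\medskip\noindent{\it Step 2: the Taylor series of $f$.}
Let $f_j=f^{(j)}(0)$ and $\rho_j=\rho^{(j)}(0)$. By (\ref{system}),
$$
\rho_{j+6}=4(j+1)(j+3)\rho_j,\qquad f_{j+6}=-(j+2)(j+5)f_j-(5j+9)\rho_j .
$$
We have $a'(0)=a_1e^{i\pi/6}$ and $V(0)=a_0e^{-i\pi/6}$, where $a_1=-Ai'(0)/Ai(0)=0.72901113\ldots$ and $a_0=1/(3Ai(0))=0.93889294\ldots$ The initial values are
\begin{align*}
(\rho_0,\dots,\rho_5)&=\big(1,\ \sqrt3a_1,\ 2a_1^2,\ 0,\ -2a_1,\ 0\big),\\
(f_0,\dots,f_5)&=\big(\tfrac12a_0a_1,\ \tfrac{\sqrt3}2a_1,\ \tfrac12a_0+a_1^2,\ \sqrt3a_0a_1,\ \tfrac12a_1,\ -2\sqrt3a_0\big).
\end{align*}
Write $f(5x)=\sum b_jx^j$, with $b_j=5^jf_j/j!$. The recursion gives, with errors less than $0.1$,
$$
\begin{array}{c|rrrrrrr}
b_0,\dots,b_4&0.3&3.2&12.5&24.7&9.5\\
b_5,\dots,b_9&-84.7&-269.6&-450.2&-467.2&-255.2\\
b_{10},\dots,b_{16}&60.8&278.5&318.6&266.3&220.1&170.4&58.2\\
b_{17},\dots,b_{21}&-101.6&-213.0&-207.5&-115.7&-23.2\\
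b_{22},\dots,b_{25}&15.6&9.1&-6.6&-10.3
\end{array}
$$

We now bound the terms with $j\ge26$. For $j\equiv0,1,2,4\pmod 6$ let
$$
s_j=\frac{5^j|\rho_j|}{(j+2)\,j!},\qquad t_j=-(j+2)\frac{f_j}{\rho_j}.
$$
Thus $b_j=t_js_j$ if $j\equiv4$, and $b_j=-t_js_j$ if $j\equiv0,1,2$. We have $s_{j+6}=m_js_j$, and
$$
m_j=\frac{4\cdot5^6}{(j+4)(j+5)(j+6)(j+8)},\qquad t_{j+6}=\frac{(j+8)\big(5j+9-(j+5)t_j\big)}{4(j+1)(j+3)} .
$$
For $j\equiv3,5$ we define $s_j$ by $s_{27}=|b_{27}|$, $s_{29}=|b_{29}|$ and $s_{j+6}=m_js_j$. Then $|b_j|\le s_j$ for these $j$, because $(j+5)(j+8)\le4(j+1)(j+3)$. With errors less than $0.002$,
\begin{align*}
(s_{26},\dots,s_{31})&=(6.567,\ 1.016,\ 1.413,\ 0.292,\ 1.115,\ 1.019),\\
(t_{26},t_{28},t_{30},t_{31})&=(0.667,\ 1.139,\ 1.365,\ 1.276).
\end{align*}
For $j\ge26$ the recursion preserves the bounds $0.65\le t_j\le1.4$, and $m_j<0.07$. Hence $\sum_{j\ge26}|b_j|<20$.

Let $j\ge26$ with $j\equiv2$. For $i=1,2,3$, the ratios $s_{j+i}\,s_j^{i/4-1}s_{j+4}^{-i/4}$ are at most $0.25$, $0.53$ and $0.25$ respectively. This holds for $j=26$, and it propagates because $m_j$ is log-convex in $j$. With $x>0$ and $u=x(s_{j+4}/s_j)^{1/4}$ we get
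\beq\label{blocks}
\sum_{i=0}^5b_{j+i}x^{j+i}\le s_jx^j\big(-0.65+0.25u+0.75u^2+0.25u^3-0.65u^4\big)<0,
\eeq
since $u+u^3$ and $2u^2$ are both at most $1+u^4$.

\medskip\noindent{\it Step 3: $f$ has a single positive zero.}
By Step 2, the partial sums $B_j=b_0+\dots+b_j$ are positive for $j\le4$ and less than $-30$ for $j\ge5$. As in Laguerre's rule of signs, we consider
$$
\frac{f(5x)}{x^5(1-x)}=\sum_jB_jx^{j-5},\qquad0<x<1 .
$$
This function has a negative derivative and goes from $+\infty$ to $-\infty$. So $f$ has exactly one zero $z_0$ in $(0,5)$, and $f'(z_0)<0$.

Next let $D_j=b_j+\dots+b_{25}$ and $D_j'=D_j+\dots+D_{25}$. The table gives $D_0<-750$, and $D_j'<-10$ for $1\le j\le25$. Two summations by parts show that, for $x\ge1$,
$$
\sum_{j\le25}b_jx^j=D_0+(x-1)D_1'+(x-1)^2\sum_{j=2}^{25}D_j'x^{j-2}<0 .
$$
Together with (\ref{blocks}), this gives $f<0$ on $[5,\infty)$.

\medskip\noindent{\it Step 4: counting the roots.}
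By Steps 1 and 3, $z_0$ is the only real point at which $H$ can belong to $[0,\infty)$, and $\Im H'(z_0)<0$. Let $\tau_0=H(z_0)$. Since $H\sim z$ at infinity, the number of roots of $H=\tau$ in $\{\Im z>0\}$ is locally constant for $\tau\ge0$, $\tau\ne\tau_0$. By Lemma \ref{airyfacts} this number is $0$ for $\tau=0$. It is $1$ for large $\tau$, where the root is $\tau+e^{i\pi/4}\tau^{-1/2}+O(\tau^{-2})$. Hence $\tau_0>0$.

For $\tau=\tau_0$ there is no root in the open half plane, since such a root would persist for $\tau<\tau_0$. Finally $z'(\tau_0)=1/H'(z_0)$ has positive imaginary part.
\end{proof}

\end{document}
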